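# Decoupling without the ε-loss for quadratic surfaces and moment curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sharp decoupling exponents for all tuples of quadratic forms are known, with an additional loss $\delta^{-\varepsilon}$. This loss was recently removed for the parabola. We prove two ε-removal theorems valid in every dimension, codimension and degree. For the surfaces of Guo and Zorin-Kranich, they give the exact order of the $\ell^pL^p$ decoupling constant for every $p>2+4n/d$. They also give it for every $2\le p<2+4n/d$ under a stability condition, which holds for definite forms and for all nonsingular systems of at least two forms. Both theorems apply to the moment curve as well.

## 1. Introduction

### 1.1 Setting

Let $m>d\ge1$, and let $\Phi=(P_1,\dots,P_m):\mathbb R^d\to\mathbb R^m$ consist of linearly independent homogeneous polynomials of degrees $k_j\ge1$. Assume that $P_j(\xi)=\xi_j$ for $j\le d$ and that the span of $1,P_1,\dots,P_m$ is translation invariant. Put $k=\max k_j$ and $\kappa=\sum k_j$. The main example is $\Phi(\xi)=(\xi,Q(\xi))$, where $Q=(Q_1,\dots,Q_n)$ is a tuple of quadratic forms. In that case $\kappa=d+2n$.

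The scales $\delta,\sigma,\rho$ are always dyadic numbers in $(0,1]$. Let $\mathcal P_\sigma$ be the partition of $[0,1)^d$ into cubes of side $\sigma$. For $\tau=a+\sigma[0,1)^d$, let $A_\tau$ be the affine map with $A_\tau\Phi(\xi)=\Phi(a+\sigma\xi)$. Fix a compact neighbourhood $U$ of $\Phi([0,1]^d)$. Let $\mathrm{Dec}_{q,p}(\delta)$ be the best constant in
$$\Big\|\sum_{\theta\in\mathcal P_\delta}f_\theta\Big\|_p\le \mathrm{Dec}_{q,p}(\delta)\Big(\sum_\theta\|f_\theta\|_p^q\Big)^{1/q},\qquad \operatorname{supp}\widehat{f_\theta}\subset A_\theta U .$$
The two standard examples [GZ, §1.5] give
$$\mathrm{Dec}_{q,p}(\delta)\gtrsim \delta^{-d(\frac12-\frac1q)}+\delta^{-d(1-\frac1q)+\frac\kappa p}.\tag{1}$$
Constants in $\lesssim$ and $\asymp$ never depend on the scales or on the functions.

### 1.2 Previous results

Guo and Zorin-Kranich [GZ] treated the cases $n=1$; $n=2$ with $2\le d\le4$; and $n=d=3$. Under two rank hypotheses they proved
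$$\mathrm{Dec}_{p,p}(\delta)\lesssim_\varepsilon\delta^{-d(\frac12-\frac1p)-\varepsilon},\qquad 2\le p\le 2+4n/d.\tag{2}$$

Guo, Oh, Zhang and Zorin-Kranich then found the exponent for every $Q$. Take $\ell$ linear combinations of the $Q_i$ with independent coefficient vectors, restrict them to a subspace of codimension $j$, and make a linear change of variables. Let $\nu_{j,\ell}$ be the least number of variables on which the resulting forms can depend. By [GOZZ, Theorem 1.1], for $2\le q\le p<\infty$ we have $\mathrm{Dec}_{q,p}(\delta)\lesssim_\varepsilon\delta^{-\Gamma_{q,p}-\varepsilon}$ with the optimal exponent
$$\Gamma_{q,p}=\max_{\substack{0\le j\le d\\0\le\ell\le n}}\Big[(d-j)\Big(1-\frac1p-\frac1q\Big)-\nu_{j,\ell}\Big(\frac12-\frac1p\Big)-\frac{2(n-\ell)}p\Big].\tag{3}$$
This contains the Bourgain–Demeter theorem for the paraboloid [BD]. The moment curve was treated in [BDG], also with an ε-loss.

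Thus only the factor $\delta^{-\varepsilon}$ can still be improved. For the parabola:

- Guth, Maldague and Wang [GMW] replaced it by a power of $\log(1/\delta)$.
- Deng, Fan, Guo, Guo and Luo [DFGGL] and Li and Yung [LY] obtained sharp bounds for the associated exponential sums.
- Du [Du] proved a lossless weak $L^6$ estimate and $\mathrm{Dec}_{2,p}(\delta)\lesssim1$ for $2\le p<6$.

For the other manifolds considered here, the lossless estimates I know of are restricted to small exponents, such as $p\le2k$ on the moment curve [GGPRY], or to special functions, such as periodic Schrödinger solutions above the critical exponent [B, KV].

### 1.3 New results

Call $Q$ **stable** if $\dim V+\dim H<d$ whenever $0\ne V\subset H\subset\mathbb R^d$ are subspaces such that the bilinear forms of all the $Q_i$ vanish on $V\times H$. Call $Q$ **nonsingular** if the gradients $\nabla Q_i$ are linearly independent at every nonzero complex common zero of the $Q_i$. A definite form is stable. So is every nonsingular tuple with $n\ge2$ (see §5), and hence a generic tuple with $n\ge2$.

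Put $s_{j,\ell}=\nu_{j,\ell}+2j$ and
$$p_-=2+\min_{s_{j,\ell}<d}\frac{4(n-\ell)}{d-s_{j,\ell}},\qquad p_+=2+\max_{j\ge0,\ \ell\ge1}\frac{4\ell}{s_{j,\ell}}.$$

**Theorem 1.** Let $Q_1,\dots,Q_n$ be linearly independent quadratic forms on $\mathbb R^d$.

(a) If $Q$ is stable and $2\le p<p_-$, then $\mathrm{Dec}_{p,p}(\delta)\asymp\delta^{-d(\frac12-\frac1p)}$.

(b) If $p_+<p<\infty$, then $\mathrm{Dec}_{p,p}(\delta)\asymp\delta^{-d+\frac{2(d+n)}p}$.

Whenever (2) holds, in particular for all the surfaces of [GZ], we have $p_-=p_+=2+4n/d$.

The localization in [GZ, §1.4] costs only a constant. So for stable $Q$ and $2\le p<2+4n/d$, the weighted extension inequality stated as the main theorem of [GZ] holds with $\varepsilon=0$.

**Corollary 2.** (i) For every nonsingular pair of quadratic forms in $d\ge2$ variables, the lower bound (1) with $q=p$ is sharp up to a constant for all $p\in[2,\infty)$ other than $2+8/d$. This includes the diagonal pairs in four variables considered in [GZ].

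(ii) Let $\Phi$ be the elliptic paraboloid $(\xi,|\xi|^2)$ in any dimension, or the moment curve $(\xi,\dots,\xi^k)$. Let $p_c=2\kappa/d$, which equals $2(d+2)/d$ and $k(k+1)$ respectively. Then
$$\mathrm{Dec}_{q,p}(\delta)\asymp\delta^{-d(\frac12-\frac1q)}\quad(2<q\le p<p_c),\qquad \mathrm{Dec}_{2,p}(\delta)\asymp\delta^{-\frac d2+\frac\kappa p}\quad(p_c<p<\infty).$$

These results follow from two general theorems. Write $f=\sum f_\theta$ and $\mathrm{Sq}f=(\sum|f_\theta|^2)^{1/2}$. With $e(t)=e^{2\pi it}$, put $\mathcal Eg(x)=\int_{[0,1]^d}g(\xi)e(x\cdot\Phi(\xi))\,d\xi$.

**Theorem A.** Assume that $\partial_v\Phi$ is nonconstant for every $v\ne0$. Let $2\le q_0<q\le p<p_0<\infty$, and suppose that $\mathrm{Dec}_{q_0,p_0}(\delta)\lesssim_\varepsilon\delta^{-d(1/2-1/q_0)-\varepsilon}$ for all $\varepsilon>0$. Then there is $\vartheta\in(0,1)$ such that
$$\|f\|_p\lesssim\|\mathrm{Sq}f\|_p^{\vartheta}\Big[\delta^{-d(\frac12-\frac1q)}\Big(\sum_\theta\|f_\theta\|_p^q\Big)^{1/q}\Big]^{1-\vartheta}.\tag{4}$$
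In particular, $\mathrm{Dec}_{q,p}(\delta)\asymp\delta^{-d(1/2-1/q)}$.

**Theorem B.** Let $2\le q\le r<\infty$. Suppose that $\mathrm{Dec}_{q,r}(\delta)\lesssim_\varepsilon\delta^{-d(1-1/q)+\kappa/r-\varepsilon}$ for all $\varepsilon>0$, and that $\|\mathcal Eg\|_r\lesssim\|g\|_q$. Then
$$\mathrm{Dec}_{q,p}(\delta)\asymp\delta^{-d(1-\frac1q)+\frac\kappa p}\qquad(r<p<\infty).$$

**What is not proved.** We do not treat the critical exponent, where some loss is necessary in general [B]. Below it we do not treat $q=2$, so Du's theorem remains stronger for the parabola itself. Nor do we treat non-stable tuples below the critical exponent. These include the hyperbolic paraboloids, which [GZ] allows. For $Q=\xi_1\xi_2$ and $q=p>2$, the inequality (4) is false, as an exponential sum along the line $\xi_2=0$ shows.

**Sources of ideas.** The induction in Proposition 4 is modelled on the proof of refined decoupling [GIOW]. Lemma 6 is a form of the high–low method [GMW]; telescoping versions of that method appear in [DFGGL, LY, Du]. The choice of scale in §4 resembles Tao's sparse decomposition [T], and Lemma 8 is a covering argument in the spirit of [KM].

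## 2. Preliminaries

We have $\Phi(a+\xi)=\Phi(a)+N_a\Phi(\xi)$, where the matrix $N_a$ is polynomial in $a$. By homogeneity, $N_a-I$ sends each coordinate into coordinates of strictly higher degree. The first $d$ columns of $N_a$ form $D\Phi(a)$. For $\tau=a+\sigma[0,1)^d$,
$$A_\tau\zeta=\Phi(a)+L_\tau\zeta,\qquad L_\tau=N_a\operatorname{diag}(\sigma^{k_j}),\qquad\det L_\tau=\sigma^\kappa .$$
Put $|x|_\tau=|L_\tau^Tx|$. Then $\sigma^k|x|\lesssim|x|_\tau\lesssim\sigma|x|$.

If $\theta=a+\sigma\theta'$, then $A_\theta=A_\tau A_{\theta'}$. So the substitution $f_\theta(x)=e(x\cdot\Phi(a))F_{\theta'}(L_\tau^Tx)$ turns a family at scale $\delta$ inside $\tau$ into a family at scale $\delta/\sigma$. We call this *rescaling*.

For any compact $U'$ we have $A_\theta U'\subset A_\tau U$, where $\tau$ is the ancestor of $\theta$ a fixed large number of generations up. Power bounds for $\mathrm{Dec}_{q,p}$ are therefore independent of $U$ up to constants, and we enlarge $U$ when needed.

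We take $U=\prod_j[-C_0^{k_j},C_0^{k_j}]$ with $C_0$ large. For $\tau\in\mathcal P_{1/2}$ and $\zeta\in U$, the $j$th coordinate of $A_\tau\zeta$ has size at most $C_0^{k_j}/2+O(C_0^{k_j-1})$. Hence $A_\theta U\subset A_\tau U$ whenever $\theta\subset\tau$. Thus $f_\tau:=\sum_{\theta\subset\tau}f_\theta$ has Fourier support in $A_\tau U$.

Fix $\varphi$ with $\widehat\varphi\in C_c^\infty$ equal to $1$ near $U$. Put $\widehat{\varphi_\tau}=\widehat\varphi\circ A_\tau^{-1}$ and $w_\tau(x)=\sigma^\kappa(1+|x|_\tau)^{-3m}$. Since $f_\tau=f_\tau*\varphi_\tau$ and $|\varphi_\tau|\lesssim w_\tau$, for $r\ge1$ we have
$$|f_\tau|^r\lesssim|f_\tau|^r*w_\tau,\qquad w_\tau(x+y)\lesssim(1+\sigma|y|)^{3m}w_\tau(x).\tag{5}$$

We also use the Remez inequality [BG]: for a nonzero polynomial $P$ of degree at most $k$ and a cube $I$,
$$|\{\xi\in I:|P(\xi)|\le t\sup\nolimits_I|P|\}|\lesssim t^{1/k}|I|.\tag{6}$$

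## 3. Proof of Theorem A

Put
$$D^s_\sigma(f)=\sigma^{-d(\frac12-\frac1s)}\Big(\sum_{\tau\in\mathcal P_\sigma}\|f_\tau\|_p^s\Big)^{1/s},\qquad S_\sigma f=\Big(\sum_{\tau\in\mathcal P_\sigma}|f_\tau|^2*w_\tau\Big)^{1/2}.$$
The quantity $D^s_\sigma(f)$ is the $s$th power mean of the numbers $\sigma^{-d/2}\|f_\tau\|_p$. Hence $\|\mathrm{Sq}f\|_p\le D^2_\delta(f)\le D^q_\delta(f)$. The last assertion of Theorem A therefore follows from (4) and (1).

We first bound $f$ by $S_\rho f$, and then bound $S_\rho f$ by $\mathrm{Sq}f$. Both estimates have errors that gain a power of $\rho$. For a fixed small $\rho$ these errors can be absorbed.

### 3.1 Local decoupling

For arbitrary functions $g=(g_\tau)_{\tau\in\mathcal P_\sigma}$, put $T_\sigma g=\sum_\tau\varphi_\tau*g_\tau$. Interpolating the hypothesis with $L^2$ orthogonality, and applying Hölder's inequality in $\tau$, gives
$$\|T_\sigma g\|_r\lesssim_\varepsilon\sigma^{-d(\frac12-\frac1s)-\varepsilon}\Big(\sum_\tau\|g_\tau\|_r^s\Big)^{1/s}\qquad(2\le r\le p_0,\ s\ge q_0).\tag{7}$$
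Enlarging $U$, we get the same bound for $\sum g_\tau$ whenever $\operatorname{supp}\widehat{g_\tau}\subset A_\tau U'$ with $U'$ a fixed compact set.

**Lemma 3.** Let $B$ range over a grid of cubes of side $R\ge\sigma^{-k}$ in $\mathbb R^m$. Let $v>0$ satisfy $v(x+y)\le C(1+|y|/R)^Cv(x)$. For $r,s$ as in (7),
$$\|vT_\sigma g\|_r\lesssim_\varepsilon\sigma^{-d(\frac12-\frac1s)-\varepsilon}\Big(\sum_B\Big(\sum_\tau\|vg_\tau\|_{L^r(B)}^s\Big)^{r/s}\Big)^{1/r}.$$

*Proof.* Let $\chi_B$ be a Schwartz function adapted to $B$, with $|\chi_B|\ge1$ on $B$ and Fourier support in $B(0,C/R)$. Since $\|L_\tau^{-1}\|\lesssim R$, the function $\chi_B(\varphi_\tau*g_\tau)$ has Fourier support in $A_\tau U'$ for a fixed $U'$. Also $\int|\varphi_\tau(x)|(1+|x|/R)^Ndx\lesssim_N1$, so
$$\|\chi_B(\varphi_\tau*g_\tau)\|_r\lesssim_N\sum_{B'}(1+\operatorname{dist}(B,B')/R)^{-N}\|g_\tau\|_{L^r(B')}.$$
By (7) and Minkowski's inequality,
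$$\|T_\sigma g\|_{L^r(B)}\lesssim\sigma^{-d(\frac12-\frac1s)-\varepsilon}\sum_{B'}(1+\operatorname{dist}(B,B')/R)^{-N}\Big(\sum_\tau\|g_\tau\|_{L^r(B')}^s\Big)^{1/s}.$$
Multiply by $\sup_Bv$, take $N$ large, and apply Young's inequality on the grid. ∎

### 3.2 Control by a square function

**Proposition 4.** For every $\eta>0$ there are $c,C>0$ such that every $f=\sum_{\theta\in\mathcal P_\rho}f_\theta$ satisfies
$$\big\|(|f|-C\rho^{-\eta}S_\rho f)_+\big\|_p\le C\rho^cD^p_\rho(f).$$

*Proof.* For $\eta=d/2$ and large $C$, the left side vanishes by Cauchy–Schwarz and (5). So it suffices to show that the statement for $\eta$ implies the statement for $(1-\frac1{2k})\eta$.

Assume that not all $f_\theta$ vanish. Choose $\sigma$ with $\rho^{1/k}\le\sigma<2\rho^{1/k}$, and set
$$\lambda=\rho^{-\eta/(4k)},\qquad H=C(\rho/\sigma)^{-\eta},\qquad S=S_\rho f.$$
For $\tau\in\mathcal P_\sigma$ put $S_{(\tau)}^2=\sum_{\theta\subset\tau}|f_\theta|^2*w_\theta$. Then $S^2=\sum_\tau S_{(\tau)}^2$ and $S>0$. By (5),
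$$S_{(\tau)}^2(x+y)\lesssim(1+\rho|y|)^{3m}S_{(\tau)}^2(x),\tag{8}$$
and the same holds for $S^2$. The rescaled form of (7) gives
$$D^p_\sigma(f)\lesssim_\varepsilon\rho^{-\varepsilon}D^p_\rho(f).\tag{9}$$

Truncate $f_\tau$ at modulus $HS_{(\tau)}$, keeping its argument. Let $u_\tau$ be the excess, so that $|u_\tau|=(|f_\tau|-HS_{(\tau)})_+$. Let $g_\tau$ be the restriction of $f_\tau-u_\tau$ to the set $\{S_{(\tau)}>\lambda\sigma^{d/2}S\}$, and let $h_\tau$ be its restriction to the complement. Then
$$f=T_\sigma u+T_\sigma g+T_\sigma h,\qquad |g_\tau|,|h_\tau|\le|f_\tau|.$$

*The term $u$.* Rescaling takes $S_{(\tau)}$ exactly to the function $S_{\rho/\sigma}$ of the rescaled family. So (7) and the statement for $\eta$ give
$$\|T_\sigma u\|_p\lesssim\rho^{-\varepsilon}(\rho/\sigma)^cD^p_\rho(f).$$

*The term $g$.* Let $B$ be a cube of side $1/\rho$. If $g_\tau$ does not vanish on $B$, then by (8) we have $S_{(\tau)}^2\gtrsim\lambda^2\sigma^dS^2$ at the centre of $B$. This holds for only $O(\lambda^{-2}\sigma^{-d})$ cubes $\tau$. Apply Lemma 3 with $R=1/\rho$, $v=1$ and $(s,r)=(q_0,p)$, followed by Hölder's inequality over those $\tau$. This gives
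$$\|T_\sigma g\|_p\lesssim\rho^{-\varepsilon}\lambda^{-2(\frac1{q_0}-\frac1p)}D^p_\sigma(f).$$

*The term $h$.* Put $\Lambda=\lambda HS$, so that $|h_\tau|\le\sigma^{d/2}\Lambda$. By (8), Lemma 3 applies with $R=1/\rho$, $v=\Lambda^{p/p_0-1}$ and $s=r=p_0$. Hence
$$\begin{aligned}\int(|T_\sigma h|-\lambda\Lambda)_+^p&\le\lambda^{p-p_0}\int|T_\sigma h|^{p_0}\Lambda^{p-p_0}\\&\lesssim\rho^{-\varepsilon}\lambda^{p-p_0}\sigma^{-d(\frac{p_0}2-1)}\sum_\tau\int|h_\tau|^{p_0}\Lambda^{p-p_0}\\&\le\rho^{-\varepsilon}\lambda^{p-p_0}D^p_\sigma(f)^p.\end{aligned}$$

We have $\rho/\sigma\asymp\rho^{1-1/k}$ and $q_0<p<p_0$. So for small $\varepsilon$, (9) and the three estimates give $\|(|f|-\lambda\Lambda)_+\|_p\lesssim\rho^{c'}D^p_\rho(f)$ for some $c'>0$. Finally, $\lambda\Lambda\lesssim\rho^{-(1-\frac1{2k})\eta}S$. ∎

**Corollary 5.** For every $\eta>0$ there is $c>0$ such that
$$\|f\|_p\lesssim\rho^{-\eta}\|S_\rho f\|_p+\rho^cD^q_\rho(f).$$

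*Proof.* Normalize $D^q_\rho(f)=1$. Take $c$ from Proposition 4 and put $\lambda=\rho^{-c/2}$. Let $f'$ be the sum of the $f_\theta$, $\theta\in\mathcal P_\rho$, with $\rho^{-d/2}\|f_\theta\|_p\le\lambda$. Let $f''$ be the sum of the others.

We have $D^p_\rho(f')\le\lambda$ and $S_\rho f'\le S_\rho f$, so Proposition 4 handles $f'$. We also have $D^{q_0}_\rho(f'')\le\lambda^{1-q/q_0}$, so (7) gives $\|f''\|_p\lesssim\rho^{-\varepsilon}\lambda^{1-q/q_0}$. Since $q>q_0$, this is a positive power of $\rho$ for small $\varepsilon$. ∎

### 3.3 The square function

**Lemma 6.** There is $\beta=\beta(\Phi,p,q)>0$ such that, for $\delta\le\rho^k$ and $f=\sum_{\theta\in\mathcal P_\delta}f_\theta$,
$$\|S_\rho f\|_p\lesssim\|\mathrm{Sq}f\|_p+\sum_{\delta<\sigma\le\rho}\sigma^\beta D^q_\sigma(f).$$

*Proof.* Put $G=(S_\rho f)^2$. Its Fourier support lies in a ball $B(0,C_1\rho)$. Choose $\widehat\psi\in C_c^\infty$ equal to $1$ on $B(0,2C_1)$, and put $\widehat{\psi_\sigma}=\widehat\psi(\cdot/\sigma)$. Then
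$$G=G*\psi_\delta+\sum_{\delta<\sigma\le\rho}G*(\psi_\sigma-\psi_{\sigma/2}).\tag{10}$$

For $\delta\le\sigma\le\rho$ and $\alpha\in\mathcal P_\sigma$, let $\tau\in\mathcal P_\rho$ contain $\alpha$, and set
$$h_\alpha=w_\tau*\sum_{\substack{\alpha'\in\mathcal P_\sigma,\ \alpha'\subset\tau\\\operatorname{dist}(\alpha,\alpha')\le C_2\sigma}}f_\alpha\overline{f_{\alpha'}}.$$
If $C_2$ is large, the omitted products $f_\alpha\overline{f_{\alpha'}}$ are annihilated by convolution with $\psi_\sigma$ and with $\psi_{\sigma/2}$. This is seen from the first $d$ frequency coordinates. In these convolutions we may therefore replace $G$ by $\sum_\alpha h_\alpha$.

*The low term.* Since $\delta|y|\lesssim|y|_\tau$ for $\tau\in\mathcal P_\rho$, we have $\int w_\tau(y)(1+\delta|y|)^{m+1}dy\lesssim1$. Hence $w_\tau*|\psi_\delta|\lesssim\omega$, where $\omega(x)=\delta^m(1+\delta|x|)^{-m-1}$. Thus $|G*\psi_\delta|\lesssim(\mathrm{Sq}f)^2*\omega$, and so $\|G*\psi_\delta\|_{p/2}\lesssim\|\mathrm{Sq}f\|_p^2$.

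*The high terms.* There is a fixed compact set $U'$ with $\operatorname{supp}\widehat{h_\alpha}\subset L_\alpha U'$. Choose $\widehat\chi\in C_c^\infty$ equal to $1$ near $U'$, and put $\widehat{\chi_\alpha}=\widehat\chi\circ L_\alpha^{-1}$. Consider the operator
$$V_\sigma g=\sum_{\alpha\in\mathcal P_\sigma}(\psi_\sigma-\psi_{\sigma/2})*\chi_\alpha*g_\alpha .$$
The term of (10) with index $\sigma$ equals $V_\sigma h$. By the inequalities of Young and Hölder,
$$\|V_\sigma\|_{\ell^sL^r\to L^r}\lesssim\sigma^{-d(1-1/s)}\qquad(1\le s,r\le\infty).\tag{11}$$

We improve this at $s=r=2$. Suppose that $\zeta$ lies in the support of the multiplier with index $\alpha$, and let $v\in\mathbb R^d$ consist of its first $d$ coordinates. Then $|\zeta|\asymp\sigma$, and the formula for $L_\alpha$ gives
$$|\zeta-D\Phi(\xi)v|\lesssim\sigma^2\quad\text{for all }\xi\in\alpha .$$
The polynomial map $\xi\mapsto\zeta-D\Phi(\xi)v$ depends linearly on $\zeta$. It vanishes identically only for $\zeta=0$, because $\partial_v\Phi$ is nonconstant for $v\neq0$. So its supremum on the unit cube is $\gtrsim|\zeta|\gtrsim\sigma$. By (6), applied to one component, a given $\zeta$ lies in $O(\sigma^{-d+1/k})$ of the supports. Plancherel's theorem now gives
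$$\|V_\sigma\|_{\ell^2L^2\to L^2}\lesssim\sigma^{-d/2+1/(2k)}.\tag{12}$$

The point $(2/q,2/p)$ lies in $(0,1)^2$. It is therefore a convex combination of $(\frac12,\frac12)$, with positive weight, and a point of $(0,1)^2$. Complex interpolation between (11) and (12) gives $\beta>0$ such that
$$\|V_\sigma h\|_{p/2}\lesssim\sigma^{2\beta-d(1-2/q)}\Big(\sum_\alpha\|h_\alpha\|_{p/2}^{q/2}\Big)^{2/q}\lesssim\sigma^{2\beta}D^q_\sigma(f)^2 .$$
Insert these bounds in (10) and take square roots. ∎

### 3.4 Conclusion

Apply Corollary 5 with $\eta=\beta/4$, obtaining $c>0$. Fix $\vartheta\in(0,1)$ with $d\vartheta\le\min(\beta,c)$. Put
$$Z=\|\mathrm{Sq}f\|_p^\vartheta D^q_\delta(f)^{1-\vartheta}\ge\|\mathrm{Sq}f\|_p.$$
Let $K(\delta)$ be the best constant in $\|f\|_p\le K(\delta)Z$. By Cauchy–Schwarz, $K(\delta)\le\delta^{-d/2}$.

Let $\rho<1$ and $\delta\le\rho^k$, and put $K^*=\max_{\delta'>\delta}K(\delta')$. For $\delta\le\sigma\le\rho$ and $\alpha\in\mathcal P_\sigma$, rescaling gives
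$$\|f_\alpha\|_p\le K^*\|\mathrm{Sq}f\|_p^\vartheta\Big[(\delta/\sigma)^{-d(\frac12-\frac1q)}\Big(\sum_{\theta\subset\alpha}\|f_\theta\|_p^q\Big)^{1/q}\Big]^{1-\vartheta}.$$
The $q$th power mean over $\alpha$ of the bracket is $\sigma^{d/2}D^q_\delta(f)$. By Jensen's inequality,
$$D^q_\sigma(f)\le K^*\sigma^{-d\vartheta/2}Z .$$
Corollary 5 and Lemma 6 now yield
$$K(\delta)\le C\rho^{-\beta/4}+C(\rho^{\beta/4}+\rho^{c/2})K^*,$$
with $C$ independent of $\rho$ and $\delta$.

Fix $\rho$ so that the coefficient of $K^*$ is at most $1/2$. Induction on $\delta$ gives $K(\delta)\le\max(\rho^{-kd/2},2C\rho^{-\beta/4})$ for all $\delta$. This proves Theorem A. ∎

## 4. Proof of Theorem B

We prove a restricted weak type estimate. We separate the interactions between distant points from the rest, and show that they are negligible. The remainder is handled by the lossless extension estimate, followed by decoupling over a short range of scales.

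Put
$$F^t_\sigma(f)=\sigma^{-d(1-\frac1q)+\frac\kappa t}\Big(\sum_{\tau\in\mathcal P_\sigma}\|f_\tau\|_t^q\Big)^{1/q}.$$
Then $F^t_1(f)=\|f\|_t$, and the rescaled hypothesis reads
$$F^r_\sigma(f)\lesssim_\varepsilon(\sigma/\delta)^\varepsilon F^r_\delta(f)\qquad(\delta\le\sigma\le1).\tag{13}$$
We also use the standard bound $\|f\|_{\ell^t(\mathbb Z^m)}\lesssim\|f\|_t$ for functions with Fourier support in a fixed compact set.

### 4.1 Two lemmas

**Lemma 7.** Let $B$ be a cube of side $1/\sigma$, let $x_B\in B$, and let $\mathcal G\subset\mathcal P_\sigma$. Then
$$\Big\|\sum_{\tau\in\mathcal G}f_\tau\Big\|_{\ell^r(B\cap\mathbb Z^m)}\lesssim\sigma^{-d(1-\frac1q)}\Big(\sum_{\tau\in\mathcal G}\big(|f_\tau|^r*w_\tau(x_B)\big)^{q/r}\Big)^{1/q}.$$

*Proof.* Put $c_\tau=(|f_\tau|^r*w_\tau(x_B))^{1/r}$. Let $F=\chi_B\sum_{\mathcal G}f_\tau$, with $\chi_B$ adapted to $B$ as in Lemma 3. By (5), $\|\chi_Bf_\tau\|_1\lesssim\sigma^{-m}c_\tau$. The Fourier transform of $\chi_Bf_\tau$ is supported within $O(\sigma)$ of $\Phi(\tau)$.

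For $z\in\mathbb R^{m-d}$ put $g_z(\xi)=\widehat F(\Phi(\xi)+(0,z))$. This function is supported in a fixed cube, vanishes unless $|z|\lesssim\sigma$, and satisfies $\|g_z\|_q\lesssim\sigma^{-m+d/q}\|c\|_{\ell^q(\mathcal G)}$. By affine invariance, the extension estimate holds on any fixed cube. Fourier inversion and Minkowski's inequality give
$$\|F\|_r\lesssim\int\|g_z\|_q\,dz\lesssim\sigma^{-d+d/q}\|c\|_{\ell^q(\mathcal G)}.$$
Now restrict $F$ to $\mathbb Z^m$. ∎

For $y\in\mathbb R^m$ define
$$|y|_{\xi,\sigma}=\max_{1\le|\gamma|\le k}\sigma^{|\gamma|}|\partial^\gamma(y\cdot\Phi)(\xi)| .$$
We have $y\cdot\Phi(a+\sigma\xi')=y\cdot\Phi(a)+L_\tau^Ty\cdot\Phi(\xi')$. By equivalence of norms on polynomials, there is $C_1$ such that
$$C_1^{-1}|y|_\tau\le|y|_{\xi,\sigma}\le C_1|y|_\tau\qquad(\xi\in\tau\in\mathcal P_\sigma).\tag{14}$$
Likewise, there is $C_2$ such that $|y|\le C_2\max_i\sup_{[0,1)^d}|\partial_i(y\cdot\Phi)|$.

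**Lemma 8.** Let $Y\subset\mathbb R^m$ be finite, and let $M\ge1$, $R>C_1$ and $\delta\le\sigma/R$. Let $Z$ be the set of $\xi\in[0,1)^d$ with both of the following properties:

(a) at most $M$ points $y\in Y$ satisfy $|y|_{\xi,\delta}\le1$;

(b) some $y\in Y$ satisfies $|y|_{\xi,\sigma}\le C_1$ and $|y|>C_2R/\sigma$.

Then $|Z|\lesssim MR^{-1/k}$.

*Proof.* For $y\in Y$ with $|y|>C_2R/\sigma$, let $\mathcal I_y$ be the family of maximal dyadic cubes $I\subset[0,1)^d$ such that $|y|_{\xi,\sigma/R}\le1$ for all $\xi\in I$. The unit cube is not in $\mathcal I_y$, by the choice of $C_2$.

Put $Z_y=\{\xi\in[0,1)^d:|y|_{\xi,\sigma}\le C_1\}$. On $Z_y$ we have $|y|_{\xi,\sigma/R}\le C_1/R<1$. By continuity, $\mathcal I_y$ covers $Z_y$.

If $I\in\mathcal I_y$, then by maximality some polynomial $\sigma^{|\gamma|}\partial^\gamma(y\cdot\Phi)$ with $|\gamma|\ge1$ exceeds $R$ in modulus somewhere on the parent of $I$. By (6), $|Z_y\cap I|\lesssim R^{-1/k}|I|$.

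Keep only the pairs $(y,I)$ with $I\in\mathcal I_y$ and $I\cap Z\ne\emptyset$. Suppose that several kept cubes share a point. They belong to distinct points $y$, and they are nested. The smallest contains some $\xi\in Z$, and each of these $y$ satisfies $|y|_{\xi,\delta}\le|y|_{\xi,\sigma/R}\le1$. By (a), there are at most $M$ of them. Hence $\sum|I|\le M$, where the sum is over kept pairs.

By (b), the sets $Z_y\cap I$ for kept pairs cover $Z$. The bound follows. ∎

### 4.2 Reduction to restricted weak type

Fix numbers $b_\theta\ge0$ with $\delta^d\sum b_\theta^q=1$, and discard the $\theta$ with $b_\theta=0$. On $\mathcal P_\delta\times\mathbb R^m$ use the measure $d\mu=\delta^{d+\kappa}b_\theta^q\,dz$. Define
$$\mathcal Tg=\sum_\theta f_\theta,\qquad f_\theta=\delta^db_\theta\,\varphi_\theta*g_\theta .$$
The numbers $\delta^db_\theta^q$ sum to $1$. So the inequalities of Young and Hölder give
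$$F^t_\delta(f)\lesssim\|g\|_{L^t(\mu)}\qquad(t\ge q).\tag{15}$$

**Claim.** For each $p>r$ there is $K$, independent of $\delta$ and $b$, such that
$$\sum_{x\in X}|\mathcal Tg(x)|\le K\mu(W)^{1/p}|X|^{1-1/p}\tag{16}$$
whenever $X\subset\mathbb Z^m$ is finite, $0<\mu(W)<\infty$ and $|g|\le1_W$.

The Claim implies Theorem B. Apply it at exponents on both sides of $p$. By Marcinkiewicz interpolation, $\mathcal T:L^p(\mu)\to\ell^p(\mathbb Z^m)$ is bounded uniformly in $\delta$ and $b$. Since $\mathcal T$ commutes with translations, averaging over translates of $\mathbb Z^m$ gives the same bound into $L^p(\mathbb R^m)$.

Now take any family $(f_\theta)$ with $F^p_\delta(f)=1$. Choose $b_\theta=\delta^{-d+\kappa/p}\|f_\theta\|_p$ and $g_\theta=f_\theta/(\delta^db_\theta)$. Then $\mathcal Tg=f$ and $\|g\|_{L^p(\mu)}=1$. Thus $\|f\|_p\lesssim1$, as required.

### 4.3 Proof of the Claim

For fixed $\delta$ and $b$, let $K$ be the best constant in (16). It is finite by (15) and the triangle inequality. Put $H=|X|/\mu(W)$, so that the right side of (16) is $K|X|H^{-1/p}$.

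We have $|f_\theta|\lesssim\delta^db_\theta$ and $\delta^d\sum b_\theta\le1$. So for $H\le H_0$, the inequality (16) holds with constant $O(H_0^{1/p})$. From now on assume $H>H_0$, where $H_0$ is a large constant.

**Step 1: remove the heavy part.** Let $W'$ be the set of $(\theta,z)\in W$ with
$$\sum_{y\in X}(1+|y-z|_\theta)^{-m-1}>H^2 .$$
The $\mu$-integral of the left side is $O(|X|)$, so $\mu(W')\lesssim\mu(W)/H$. If $H_0$ is large, the definition of $K$ shows that $g1_{W'}$ contributes at most $\frac12K|X|H^{-1/p}$.

Replace $g$ by $g1_{W\setminus W'}$ and write $f=\mathcal Tg$. It suffices to prove
$$\sum_{x\in X}|f(x)|\lesssim|X|H^{-1/p}\tag{17}$$
with a constant independent of $K$, since then $K\le C+K/2$.

Call $\theta$ *active at $x$* if there is $(\theta,z)\in W\setminus W'$ with $|x-z|_\theta\le H$. By the decay of $\varphi$,
$$\sum_{\theta\text{ not active at }x}|f_\theta(x)|\lesssim H^{-1}.\tag{18}$$
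If $\theta$ is active at $x$, then
$$\#\{y\in X:|y-x|_\theta\le H\}\le H^2(1+2H)^{m+1}\le M:=H^{m+4}.\tag{19}$$
By (18), it suffices to sum over the set $X'$ of points of $X$ at which some $\theta$ is active.

**Step 2: choose a scale.** Let $R$ be a power of $2$ with $R\asymp(MH^2)^k$. Both $M$ and $R$ are comparable to fixed powers of $H$, and $p>r$. So we can fix a large integer $J$, and then a small $\varepsilon>0$, both independent of $H$, such that
$$M^{1/J}R^{J\varepsilon}H^{-1/r}\lesssim H^{-1/p}.\tag{20}$$

If $\delta R^J>1$, then (13) and (15) give $\|f\|_{\ell^r(\mathbb Z^m)}\lesssim R^{J\varepsilon}\mu(W)^{1/r}$. In that case (17) follows from Hölder's inequality and (20).

Otherwise put $\sigma_j=\delta R^j$ for $0\le j\le J$. Let $N_j(x)$ be the number of points of $X$ in the dyadic cube of side $1/\sigma_j$ containing $x$. For $x\in X'$, (19) gives
$$M\ge N_0(x)\ge\dots\ge N_J(x)\ge1.$$
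Hence $X'$ is covered by the sets
$$X_j=\{x\in X':N_{j-1}(x)\le M^{1/J}N_j(x)\},\qquad1\le j\le J .$$

Fix $j$ and put $\sigma=\sigma_j$. Let $\mathcal B$ be the family of dyadic cubes of side $1/\sigma$ that meet $X_j$. By the definition of $X_j$,
$$\text{each dyadic cube of side }R/\sigma\text{ contains at most }M^{1/J}\text{ cubes of }\mathcal B.\tag{21}$$
For each $B\in\mathcal B$ choose $x_B\in B\cap X_j$. Call $\tau\in\mathcal P_\sigma$ *crowded for $B$* if some $y\in X$ satisfies
$$|y-x_B|_\tau\le1\quad\text{and}\quad|y-x_B|>C_2R/\sigma .$$

**Step 3: the crowded cubes.** Let $x\in B$, and let $Z$ be the set in Lemma 8 for $Y=X-x_B$. Suppose that $\theta$ is active at $x$ and lies in a cube $\tau$ that is crowded for $B$. We check that $\theta\subset Z$.

Property (b) follows from (14). For (a), let $\xi\in\theta$ and $|y-x_B|_{\xi,\delta}\le1$. Then $|y-x|_\theta\le C_1+O(\delta/\sigma)\le H$, so (19) applies.

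By (18), Hölder's inequality, Lemma 8 and $q\ge2$,
$$\sum_{\tau\text{ crowded for }B}|f_\tau(x)|\lesssim H^{-1}+\delta^d\sum_{\theta\subset Z}b_\theta\le H^{-1}+|Z|^{1-1/q}\lesssim H^{-1}.\tag{22}$$

**Step 4: the remaining cubes.** Let $f^B$ be the sum of the $f_\tau$ with $\tau$ not crowded for $B$. For fixed $\tau$, let $Y_\tau$ be the set of points $x_B$ such that $\tau$ is not crowded for $B$.

Two points of $Y_\tau$ in one $|\cdot|_\tau$-ball of radius $1/2$ are at Euclidean distance at most $C_2R/\sigma$. By (21), such a ball contains $O(M^{1/J})$ points of $Y_\tau$. Therefore
$$\sum_{x\in Y_\tau}w_\tau(x-z)\lesssim M^{1/J}\sigma^\kappa\qquad(z\in\mathbb R^m).$$
Use Lemma 7 and Minkowski's inequality (as $q\le r$), then this bound, and finally (13) and (15):
$$\begin{aligned}\Big(\sum_{B\in\mathcal B}\|f^B\|_{\ell^r(B\cap\mathbb Z^m)}^r\Big)^{1/r}&\lesssim\sigma^{-d(1-\frac1q)}\Big(\sum_\tau\Big(\sum_{x\in Y_\tau}|f_\tau|^r*w_\tau(x)\Big)^{q/r}\Big)^{1/q}\\&\lesssim M^{1/J}F^r_\sigma(f)\\&\lesssim M^{1/J}R^{J\varepsilon}\mu(W)^{1/r}.\end{aligned}$$
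Together with (22), Hölder's inequality and (20), this gives
$$\sum_{x\in X_j}|f(x)|\lesssim|X|\big(H^{-1}+M^{1/J}R^{J\varepsilon}H^{-1/r}\big)\lesssim|X|H^{-1/p}.$$
Summing over the $J$ values of $j$ proves (17), and with it the Claim and Theorem B. ∎

## 5. Proofs of Theorem 1 and Corollary 2

All the lower bounds follow from (1). At $q=p$, the $(j,\ell)$ term of (3) equals
$$(2d-s_{j,\ell})\Big(\frac12-\frac1p\Big)-\frac{2(n-\ell)}p.\tag{23}$$

**Theorem 1(a).** The case $p=2$ is Plancherel's theorem, so let $2<p<p_-$.

If $H$ has codimension $j$ and $V$ is the common radical of the forms $Q_i|_H$, then $Q|_H$ depends on $d-j-\dim V$ variables and no fewer. Stability therefore says that $s_{0,n}=d$ and that $s_{j,n}>d$ for $j\ge1$. In particular, $\partial_v\Phi$ is nonconstant for $v\ne0$. Also, the $(0,n)$ term of (3) equals $d(\frac12-\frac1q)$ for all $q$ and $p$.

At $q=p$, the $(j,\ell)$ term minus the $(0,n)$ term is
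$$(d-s_{j,\ell})\Big(\frac12-\frac1p\Big)-\frac{2(n-\ell)}p .$$
This is strictly negative for $(j,\ell)\ne(0,n)$. For $\ell=n$ this follows from stability, and for $\ell<n$ it follows from $p<p_-$. By continuity there are $2\le q_0<p<p_0$ with $\Gamma_{q_0,p_0}=d(\frac12-\frac1{q_0})$. Apply Theorem A with $q=p$.

**Theorem 1(b).** Linear independence gives $s_{j,\ell}\ge1$ for $\ell\ge1$, so $p_+$ is finite. Choose $r$ with $p_+<r<p$. By (23), the $(0,0)$ term is the largest at exponent $r$. Thus $\Gamma_{r,r}=d(1-\frac1r)-\frac\kappa r$.

By [GOZZ, Corollary 2.3], linearly independent forms satisfy $\|\mathcal Eg\|_r\lesssim\|g\|_r$ whenever $r>2+\max_{j\ge1,\,\ell\le n}4\ell/s_{j,\ell}$. Our $r$ is in this range. Theorem B with $q=r$ gives $\mathrm{Dec}_{r,p}(\delta)\lesssim\delta^{-d(1-1/r)+\kappa/p}$. Hölder's inequality in $\theta$ then gives the stated bound for $\mathrm{Dec}_{p,p}$.

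**The value of $p_\pm$.** Suppose that (2) holds. Since (3) is optimal, every term (23) at $p=2+4n/d$ is at most $d(\frac12-\frac1p)$. This is equivalent to
$$s_{j,\ell}\ge\ell d/n\quad\text{for all }j,\ell.\tag{24}$$
It follows that $p_+\le2+4n/d\le p_-$. The pairs $(0,n)$ and $(0,0)$ give equality. ∎

**Nonsingular tuples with $n\ge2$ are stable.** Let $M_i$ be the symmetric matrix of $Q_i$, and suppose that $V\subset H$ violate stability. Then $M_iV\subset H^\perp$ and $\dim H^\perp\le\dim V$. So some nontrivial complex combination of $M_1$ and $M_2$ annihilates a nonzero $v\in V\otimes\mathbb C$. All the $Q_i$ vanish at $v$, because $V\subset H$. Their gradients are dependent there, which is a contradiction.

**Corollary 2(i).** A nonsingular pair is stable, so $s_{j,2}\ge d$.

Every nontrivial combination of the two forms has rank at least $d-1$. Otherwise its complex kernel, having dimension at least $2$, would contain a nonzero zero of a complementary form in the pencil. That point would be singular.

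Restriction to a subspace of codimension $j$ lowers the rank by at most $2j$. Hence $s_{j,1}\ge d-1\ge d/2$. Thus (24) holds, and Theorem 1 applies with $p_\pm=2+8/d$.

The diagonal pairs of [GZ] are $\sum a_i\xi_i^2$ and $\sum b_i\xi_i^2$, with $a_ib_j\ne a_jb_i$ for $i\ne j$. A nonzero common zero $v$ has two nonzero coordinates $v_i,v_j$. The corresponding minor of the gradients is $4v_iv_j(a_ib_j-a_jb_i)\ne0$. So these pairs are nonsingular.

**Corollary 2(ii).** We have $\mathrm{Dec}_{2,p_c}(\delta)\lesssim_\varepsilon\delta^{-\varepsilon}$, by [BD] for the paraboloid and by [BDG] for the moment curve. We also have $\|\mathcal Eg\|_{p_c}\lesssim\|g\|_2$, by [S] and [Dr] respectively. Apply Theorem A with $(q_0,p_0)=(2,p_c)$ and Theorem B with $(q,r)=(2,p_c)$. ∎
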